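\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Open Level Lines and Solitons in Almost Periodic Two-Dimensional Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Novikov's problem for an arbitrary almost periodic function on the plane, in particular for any number of quasiperiods. We prove that either unbounded level lines occur at one level at most, or all level lines lie in parallel strips of a fixed width. This alternative was known for three quasiperiods. The proof uses almost periods to bring back the distant parts of a connected sublevel set. We deduce that every almost periodic function on the plane has local extrema, and we construct a smooth almost periodic function on $\R^3$ with no critical points. As an application, the nonlinear Schr\"odinger equation has solitons near the ground level in every weak almost periodic planar medium, while this fails in all higher dimensions.
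\end{abstract}

\section{Introduction}\label{s1}

This paper deals with the level lines $g(x)=c$, $x\in\R^2$, of an almost periodic function. The basic example is a function with $d$ quasiperiods,
\begin{equation}\label{qp}
g(x)=G(\theta_1+\omega_1\cdot x,\dots,\theta_d+\omega_d\cdot x)\,,\quad \omega_j\in\R^2\,,
\end{equation}
where $G$ is $2\pi$-periodic in each variable. The description of the unbounded, or {\em open}, level lines is known as Novikov's problem \cite{N82}. An open line is called {\em regular} if it stays in a straight strip, and {\em chaotic} otherwise. For $d=3$ the level lines are semiclassical orbits of an electron in a metal in a magnetic field. Surveys can be found in \cite{DL,DMN}.

The case $d=3$ has been studied in depth. Following the work of Zorich \cite{Zo}, Dynnikov \cite{D93,D99} proved that if open lines occur at more than one level, then they are regular and their direction is determined by an integer vector. Chaotic lines do exist, but they are confined to a single level. These results rest on the topology of surfaces in the three-dimensional torus, and much less is known for larger $d$. For $d=4$, regularity holds for an open dense set of data \cite{N99,DN}. For arbitrary $d$, the levels that carry open lines or arbitrarily large closed lines form an interval or a point \cite{DMN}. Maltsev \cite{Ma} showed that potentials with dihedral symmetry have open lines at a single level only. As far as we know, it has remained open for every $d\geq4$ whether chaotic lines can occur throughout an interval of levels. We prove that they cannot. No smoothness, genericity or arithmetic condition is required, and the number of quasiperiods may be infinite.

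Our starting point is an idea from the variational theory of almost periodic equations on the line. It is due to Serra, Tarallo and Terracini \cite{STT}, and was developed for gap solitons by Pankov \cite{Pa}. One arranges that a Palais--Smale sequence escapes to infinity without jumps. It must then pass by almost periods of the coefficients, and these translate it back at an arbitrarily small cost in energy. In the plane an escaping path could avoid a prescribed set of almost periods. However, the differences of its points still contain almost periods. We use them to translate an unbounded component of a sublevel set into a component at a slightly higher level. Together with Hopf's chord theorem \cite{Ho}, this confines the component to a strip.

Inside a strip the one-dimensional argument applies in its original form, and shows that every almost periodic function on the plane has local extrema. In dimension three even critical points may be absent. Our example combines two classical devices: collecting critical points in a connected set \cite{Ta}, and pushing them to infinity \cite{Ph}.

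These facts have consequences for the almost periodic nonlinear Schr\"odinger equation. On the line it has solitons with energy arbitrarily close to the ground level \cite{Pa}. In higher dimensions the published results known to us need extra information on the coefficients, such as genericity \cite{ACM} or a stable critical point of an effective potential \cite{AM}. We obtain solitons for every bounded almost periodic potential on the plane, at all large frequencies. In dimensions $N\geq3$ we show that the theorem on solitons near the ground level is false. We do not treat strong planar media at a fixed frequency, and our example does not exclude solutions of higher energy.

Section~\ref{s2} collects the facts we quote, and Section~\ref{s3} states the results. Sublevel sets are studied in Section~\ref{s4}, and the main theorem is proved in Section~\ref{s5}. Sections~\ref{s6} and \ref{s7} concern critical points in dimensions two and three. Solitons are treated in Section~\ref{s8}.

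\section{Preliminaries}\label{s2}

A bounded continuous function $g:\R^N\to\R$ is {\em almost periodic} if its translates form a precompact set in the uniform norm (see \cite{LZ}). Such a function is uniformly continuous. The sets of almost periods
$$
T_\delta=\{\tau\in\R^N:\|g(\cdot+\tau)-g\|_\infty<\delta\}
$$
are open symmetric neighborhoods of $0$, and $T_\delta+T_\delta\subset T_{2\delta}$. By precompactness,
\begin{equation}\label{cover}
\text{every } X\subset\R^N \text{ has a finite subset } F \text{ such that } X\subset F+T_\delta\,.
\end{equation}
Taking $X=\R^N$, we see that every point lies within a fixed distance of $T_\delta$. Taking for $X$ a ray with direction $e$, we obtain a {\em returning sequence} $t_k\to\infty$ such that $t_ke\in T_{1/k}$.

The {\em frequency module} $\mathfrak M(g)$ is the additive group generated by the Fourier exponents of $g$. The function $g$ is a uniform limit of trigonometric polynomials with exponents in $\mathfrak M(g)$. We use Kronecker's theorem in the following form. Let $\lambda_j,\theta_j$ be finitely many real numbers, and suppose that every integer relation $\sum n_j\lambda_j=0$ implies $\sum n_j\theta_j=0$. Then $t\in\R$ can be chosen so that all the numbers $\theta_j+t\lambda_j$ are arbitrarily close to $2\pi\Z$.

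\smallskip

Now let $N=2$. A {\em traverse} with direction $e$ is a simple curve $\gamma:\R\to\R^2$ that lies in a strip parallel to $e$ and satisfies $\gamma(t)\cdot e\to\pm\infty$ as $t\to\pm\infty$. By the Jordan theorem its complement has two components, the {\em sides} of $\gamma$. Each side contains one of the two half-planes outside the strip. In particular, disjoint traverses have parallel directions.

A vector $v$ is a {\em chord} of a set $X$ if $X\cap(X+v)\neq\emptyset$. We quote two facts of plane topology.

\begin{prop}[\cite{Ho}]\label{hopf}
If $v$ is a chord of a compact connected subset of the plane, then so is $v/n$ for every positive integer $n$.
\end{prop}

The same is true for an open connected set, since the ends of a chord can be joined by a path in it.

\begin{prop}[{\cite[Chapter V]{Ne}}]\label{newman}
If a closed subset of the plane separates two points, then one of its components separates them.
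\end{prop}

\section{Statement of Problem and Main Result}\label{s3}

Let $g$ be an almost periodic function on $\R^2$. A {\em level line} is a connected component of a set $\{g=c\}$, and it is {\em open} if it is unbounded. A set contained in a strip parallel to $e$ {\em passes through} the strip if $x\cdot e$ is unbounded on it both above and below. We introduce the two percolation thresholds
\begin{align*}
c_-&=\inf\{c:\{g<c\}\text{ has an unbounded component}\}\,,\\
c_+&=\sup\{c:\{g>c\}\text{ has an unbounded component}\}\,.
\end{align*}
If there is an open line at the level $c$, then $c_-\leq c\leq c_+$. Thus $c_-<c_+$ whenever open lines occur at two different levels.

\begin{theorem}\label{main}
If $c<c_-$ or $c>c_+$, the level lines at the level $c$ have uniformly bounded diameters. If $c_-<c_+$, there are a unit vector $e$ and a number $w>0$ with the following properties.

$(a)$ Every level line, at every level, lies in a strip of width $w$ parallel to $e$.

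$(b)$ There is a nonzero $\xi\in\mathfrak M(g)$ such that $\xi\cdot e=0$.

$(c)$ At every level $c\in(c_-,c_+)$ some level line passes through its strip. If $g\in C^1$, then, except at countably many levels, so does every open level line that contains no critical point.
\end{theorem}

For a function (\ref{qp}), statement $(b)$ says that the strips are orthogonal to a nonzero vector $\sum m_j\omega_j$ with integer coefficients. The first assertion of the theorem is elementary (compare \cite{DMN}).

\begin{cor}\label{sym}
Let $\mathcal R\neq\pm I$ be a rotation, and suppose that $g\circ\mathcal R$ is a uniform limit of translates of $g$. Then open lines occur at one level at most.
\end{cor}

The next two results determine the dimensions in which almost periodicity forces critical points. Local extrema are not required to be strict.

\begin{theorem}\label{extr}
Every almost periodic function on $\R^2$ has infinitely many points of local extremum.
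\end{theorem}

\begin{theorem}\label{three}
For every $N\geq3$ there is a smooth function on $\R^N$ that has no critical points and is almost periodic together with all its derivatives.
\end{theorem}

\section{Components of Sublevel Sets}\label{s4}

We repeatedly use the following remark. If $g<c$ on a set $X$ and $\tau\in T_\delta$, then $g<c+\delta$ on $X+\tau$.

\begin{lemma}\label{free}
Let $c<c_+$, and let $D$ be a component of $\{g<c\}$. Then there is a nonempty open set of vectors that are not chords of $D$.
\end{lemma}

{\em Proof\/}. Choose $\delta>0$ with $c+3\delta<c_+$, and fix $a\in D$. Let $D'$ be the component of $\{g<c+2\delta\}$ that contains $D$. For $\sigma\in T_{2\delta}$ the set $D+\sigma$ lies in one component of $\{g<c+2\delta\}$, namely that of $a+\sigma$. If this component differs from $D'$ for some $\sigma\in T_{2\delta}$, the same holds for all nearby $\sigma$, and the lemma follows.

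Suppose instead that $a+T_{2\delta}\subset D'$. On the closure of $a+T_{2\delta}$ we have $g\leq g(a)+2\delta<c+2\delta$, so this closure also lies in $D'$. Let every point of the plane be within distance $L$ of $T_\delta$. Since $D'$ is open and connected, there is a compact path-connected set $Q\subset D'$ that contains all points $a+\sigma$ with $\sigma\in T_{2\delta}$ and $|\sigma|\leq3L$. Hence, whenever $\tau,\tau'\in T_\delta$ and $|\tau'-\tau|\leq3L$, the points $a+\tau$ and $a+\tau'$ are joined by a path in
$$
Q+\tau\subset\{g<c+3\delta\}\,.
$$

Let $b$ be any point. Divide a large circle centered at $b$ into arcs of length at most $L$. Choose $\tau_j\in T_\delta$ so that $a+\tau_j$ is within $L$ of the $j$-th division point. Joining consecutive points $a+\tau_j$ as above, we get a closed path in $\{g<c+3\delta\}$ that follows the circle within distance $2L+\operatorname{diam}Q$. If the radius is large, this path winds once around $b$. Thus all components of $\{g>c+3\delta\}$ are bounded, contrary to $c+3\delta<c_+$.

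\hfill$\Box$

\begin{lemma}\label{strip}
Let $c<c_+$, and let $D$ be an unbounded component of $\{g<c\}$. Then $D$ lies in a strip. For every $c'>c$, the component of $\{g<c'\}$ that contains $D$ contains a traverse parallel to this strip.
\end{lemma}

{\em Proof\/}. Choose $\delta>0$ with $c+2\delta<\min(c',c_+)$. Let $D'$ be the component of $\{g<c+\delta\}$ that contains $D$. Lemma~\ref{free} gives an open set of vectors that are not chords of $D'$. An unbounded set cannot lie in two nonparallel strips, so this open set contains a vector $\sigma$ such that $D$ lies in no strip parallel to $\sigma$. Choose orthogonal coordinates in which $\sigma$ is horizontal and $x_2$ is unbounded above on $D$.

There is an open interval $I\subset(0,\infty)$ such that $D'$ has no horizontal chord with length in $I$. By Proposition~\ref{hopf}, it has none with length in $\bigcup_n nI$, and this union contains a half-line. Hence there is a constant $C$ such that
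\begin{equation}\label{thin}
|x_1-x_1'|\leq C\quad\text{whenever } x,x'\in D' \text{ and } x_2=x_2'\,.
\end{equation}

Consider the symmetric set of return vectors
$$
P=\{\tau\in T_\delta: D\cap(D+\tau)\neq\emptyset\}\,.
$$
For $\tau\in P$, the set $D+\tau$ is a connected subset of $\{g<c+\delta\}$ that meets $D$. Together with (\ref{cover}) this gives
\begin{equation}\label{ret}
D+P\subset D'\,,\qquad D\subset F+P\,,
\end{equation}
where $F\subset D$ is finite. In particular, $\tau_2$ is unbounded above on $P$.

We now argue as in the construction of a rotation number. Since $D$ is connected, for some $y_0$ and every $y\geq y_0$ we can choose a point $(u(y),y)\in D$. Any compact interval of such heights is covered by the projection of a path in $D$. Hence $u$ is locally bounded, by (\ref{thin}). It follows from (\ref{thin}) and (\ref{ret}) that
\begin{equation}\label{quasi}
|u(y+\tau_2)-u(y)-\tau_1|\leq C\,,\quad y\geq y_0\,,\ \tau\in P\,,\ \tau_2\geq0\,.
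\end{equation}
For $\tau_2>0$ we iterate this inequality, starting from the points of $[y_0,y_0+\tau_2]$, and obtain
$$
\limsup_{y\to\infty}\left|\frac{u(y)}{y}-\frac{\tau_1}{\tau_2}\right|\leq\frac{C}{\tau_2}\,.
$$
As $\tau_2$ can be arbitrarily large, $u(y)/y$ has a finite limit $k$, and
$$
|\tau_1-k\tau_2|\leq C\,.
$$
This inequality holds for all $\tau\in P$: for $\tau_2<0$ by symmetry, and for $\tau_2=0$ by (\ref{quasi}). By (\ref{ret}), $D$ lies in a strip.

What we have proved applies to $D'$ as well, so $D'$ lies in a parallel strip. It passes through that strip, because it contains a translate of the unbounded symmetric set $P$. Rotate the coordinates to make the strip vertical. Take a square grid so fine that $g$ oscillates by less than $\delta$ on each closed square. The closed squares that meet $D'$, with adjacency across sides, form a connected graph. It has finitely many squares in each row and meets all rows.

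After one row is removed, this graph has finitely many components. So there is an infinite component above the row and another below it. By K\"onig's lemma each of them contains an infinite simple path. Join these two paths by a shortest path in the graph, and discard their initial pieces. The polygon through the centers of the resulting squares is a traverse. It lies in the component of $\{g<c+2\delta\}$ that contains $D$.

\hfill$\Box$

\begin{prop}\label{trav}
If $c_-<c_+$, there is a unit vector $e$ such that, for every $c\in(c_-,c_+)$, each of the sets $\{g<c\}$ and $\{g>c\}$ contains a traverse with direction $e$.
\end{prop}

{\em Proof\/}. Lemma~\ref{strip}, applied at a level between $c_-$ and $c$, gives a traverse in $\{g<c\}$. Applied to $-g$, it gives one in $\{g>c\}$. For $\alpha\leq\beta$, a traverse in $\{g<\alpha\}$ and a traverse in $\{g>\beta\}$ are disjoint, hence parallel. So all these traverses are parallel.

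\hfill$\Box$

\section{Proof of Main Result}\label{s5}

Let $c+\delta<c_-$, and suppose that $\{g=c\}$ has components $Z_k$ with diameters tending to infinity. Pick $z_k\in Z_k$. By (\ref{cover}), after passing to a subsequence we have $z_k-z_1\in T_\delta$ for all $k$. The union of the sets $Z_k-z_k+z_1$ is then an unbounded connected subset of $\{g<c+\delta\}$, which is impossible. The case $c>c_+$ is symmetric.

From now on $c_-<c_+$. We choose coordinates in which the vector $e$ of Proposition~\ref{trav} is vertical. Fix $c_-<\alpha<\beta<c_+$ and vertical traverses
$$
\gamma\subset\{g<\alpha\}\,,\qquad\gamma'\subset\{g>\beta\}\,.
$$
Put $\bar c=(\alpha+\beta)/2$ and $\delta=(\beta-\alpha)/2$. Then
\begin{equation}\label{barrier}
\gamma+\tau\subset\{g<\bar c\}\,,\qquad\gamma'+\tau\subset\{g>\bar c\}\,,\qquad\tau\in T_\delta\,.
\end{equation}

\smallskip

{\em Proof of $(a)$\/}. Every point is within a fixed distance of $T_\delta$. Hence there is $w$ such that each open vertical strip of width $w$ contains a traverse from each family in (\ref{barrier}). A level line is connected and misses one of the two families. So it cannot have points on both sides of such a strip.

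\hfill$\Box$

{\em Proof of $(b)$\/}. Let $s$ and $s'$ be the suprema of $x_1$ on $\gamma$ and $\gamma'$. For $\tau\in T_\delta$, the traverse $\gamma'+\tau$ lies on one side of $\gamma$. This side is determined by any single point of $\gamma'+\tau$, so it is locally constant in $\tau$. If it is the left side, then $s'+\tau_1\leq s$. If it is the right side, then $\gamma$ lies on the left of $\gamma'+\tau$, and $s\leq s'+\tau_1$. Since $T_\delta$ is open, equality cannot hold in either case. Thus
\begin{equation}\label{miss}
v+te\notin T_\delta\quad\text{for all }t\in\R\,,\quad\text{where } v=(s-s',0)\,.
\end{equation}

Suppose that no nonzero element of $\mathfrak M(g)$ is orthogonal to $e$. Approximate $g$ within $\delta/3$ by a trigonometric polynomial with exponents $\xi_j\in\mathfrak M(g)$. An integer relation $\sum n_j\,\xi_j\cdot e=0$ implies $\sum n_j\xi_j=0$, and hence $\sum n_j\,\xi_j\cdot v=0$. By Kronecker's theorem we can make all the numbers $\xi_j\cdot(v+te)$ arbitrarily close to $2\pi\Z$. Then $v+te\in T_\delta$, contrary to (\ref{miss}).

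\hfill$\Box$

{\em Proof of $(c)$\/}. Let $c\in(c_-,c_+)$, and take vertical traverses in $\{g<c\}$ and $\{g>c\}$. By Proposition~\ref{newman}, some component of $\{g=c\}$ separates them. It meets every horizontal segment joining them, and so passes through its strip.

For a point $a$, let $c(a)$ be the infimum of those $c$ for which the component of $a$ in $\{g<c\}$ contains a traverse. Suppose that $c<c_+$ and that an unbounded component $D$ of $\{g<c\}$ contains no traverse. By Lemma~\ref{strip}, $c=c(a)$ for every $a\in D$, in particular for a point with rational coordinates. So there are only countably many such levels. We exclude them, the analogous levels for the sets $\{g>c\}$, and $c_\pm$.

Let $g\in C^1$, and let $Z$ be an open level line without critical points at one of the remaining levels $c$. Then $Z$ is a properly embedded curve. If it does not pass through its strip, it lies in a half-strip, and so does one component of its complement. A thin collar of $Z$ in that component is connected and unbounded, and $g-c$ has constant sign on it. Hence $\{g<c\}$ or $\{g>c\}$ has an unbounded component inside a half-strip. This component contains no traverse, a contradiction.

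\hfill$\Box$

{\em Proof of Corollary~\ref{sym}\/}. Suppose that $c_-<c_+$, and take $\gamma,\gamma'$ as above. We have $g\circ\mathcal R>\beta$ on $\mathcal R^{-1}\gamma'$. Hence $g>\alpha$ on some translate of $\mathcal R^{-1}\gamma'$. This translate is a traverse that is disjoint from $\gamma$ and not parallel to it, which is impossible.

\hfill$\Box$

\section{Descending Sequences}\label{s6}

Here we prove Theorem~\ref{extr}. The sequence $x_n$ below plays the role of the special Palais--Smale sequences of \cite{STT,Pa}.

\begin{prop}\label{desc}
If $\inf g<c_+$, then $g$ has a point of local minimum.
\end{prop}

{\em Proof\/}. Choose $x_0$, $\delta>0$ and $c$ with $g(x_0)+\delta<c<c_+$. Let $r>0$ be such that $T_\delta$ contains the closed disc of radius $r$ about $0$. Define $x_{n+1}$ as a point where $g$ attains its minimum on the disc $|x-x_n|\leq r$. Then $g(x_n)$ is nonincreasing and tends to a limit $c^*$. All these discs lie in one component of $\{g<c\}$. By Lemma~\ref{strip}, the sequence $x_n$ stays in a strip. Let $e$ be its direction.

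If $x_n\cdot e$ is bounded, put $t_k=0$ and $n_k=k$. Otherwise we may assume that it is unbounded above, and we take a returning sequence $t_k\to\infty$ along $e$. Since $|x_{n+1}-x_n|\leq r$, there are $n_k\to\infty$ with $|x_{n_k}\cdot e-t_k|\leq r$ for large $k$. In both cases $x_{n_k}-t_ke$ is bounded, and converges along a subsequence to a point $x^*$. For $|v|\leq r$ we get
$$
g(x^*+v)=\lim g(x_{n_k}+v)\geq\lim g(x_{n_k+1})=c^*=g(x^*)\,.
$$

\hfill$\Box$

{\em Proof of Theorem~\ref{extr}\/}. We may assume that $g$ is not constant. If $c_+<\sup g$, then some set $\{g>c\}$ has a bounded component, and this component contains a local maximum. Otherwise Proposition~\ref{desc} gives a local minimum.

Suppose that there are only finitely many local extrema, and let $x^*$ be one of them, say a minimum. It is strict, since nearby points with the same value would be local minima too. So $g>g(x^*)+2\delta$ on a small circle around $x^*$, for some $\delta>0$. Each translate of this circle by an element of $T_\delta$ then encloses a local minimum, a contradiction.

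\hfill$\Box$

\section{An Example in Dimension Three}\label{s7}

In this section ``periodic'' means invariant under a lattice $\ell\Z^3$, and we pass to sublattices freely. Theorem~\ref{three} follows from the next statement, which is also used in Section~\ref{s8}.

\begin{prop}\label{an}
There are smooth periodic functions $a_n$ on $\R^3$, with nested period lattices, and numbers $r_n>0$ such that:

$(a)$ $\nabla a_n(x)\neq0$ for $|x|\leq n$;

$(b)$ for every $z\in\R^3$ there is a vector $e$, independent of $n$, such that $e\cdot\nabla a_n(x)>0$ whenever $|x-z|\leq r_n$ and $\nabla a_n(x)\neq0$.
\end{prop}

Indeed, if positive numbers $\varepsilon_n$ decrease fast enough, the series $g=\sum\varepsilon_na_n$ converges uniformly with all derivatives. By $(a)$ and $(b)$, $e\cdot\nabla g(z)>0$. For $N>3$ we let $g$ depend on the first three coordinates only.

A {\em net} is a connected, periodic, locally finite graph in $\R^3$ whose edges are smooth compact arcs meeting only at their ends. Let $q$ be a smooth periodic function. Let $\Gamma$ be a finite disjoint union of nets that contains all critical points of $q$. The pair $(q,\Gamma)$ is {\em admissible} if $q$ is constant on each net, and each net is of one of two kinds.
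\begin{description}
\item[Ordinary:] the interiors of its edges contain no critical point.
\item[Extremal:] in a neighborhood of the net, $q$ is everywhere larger off the net than on it, or everywhere smaller. Moreover, the Hessian of $q$ has rank two in the interiors of the edges.
\end{description}

For example, put $s_i=\sin^2(x_i/2)$ and
$$
q_0=s_1s_2+s_2s_3+s_3s_1-2s_1s_2s_3\,.
$$
We have $\partial q_0/\partial s_1=s_2(1-s_3)+s_3(1-s_2)$, and similarly for $s_2,s_3$. So the critical points are those where two of the $s_i$ equal $0$ or two of them equal $1$. They form the two cubic grids $\{q_0=0\}$ and $\{q_0=1\}$, both of which are extremal nets. We denote their union by $\Gamma_0$.

\begin{lemma}\label{move}
Let $(q,\Gamma)$ be admissible, $O$ a periodic open neighborhood of $\Gamma$, and $B$ a closed ball centered at $0$. Then there is an admissible pair $(q',\Gamma')$ such that $\Gamma'\subset O\setminus B$ and $q'-q$ is supported in $O$.
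\end{lemma}

{\em Proof\/}. Call a net {\em collapsible} if, modulo its lattice, it is obtained from a net disjoint from $B$ by successively attaching finitely many edges, each with one free end.

{\bf Step 1}. Every net $S$ contains a collapsible net $S_1$ with the same vertices. Let $\ell\Z^3$ be the lattice of $S$. Join one vertex by edge paths to its translates by the three generators. Repeat these paths along the lines of the cubic grid with nodes $k\ell(1,1,1)+2k\ell\Z^3$. This gives a net $S_0\subset S$ whose distance from the grid is bounded independently of $k$. For large $k$ it misses $B$. In the finite graph $S/2k\ell\Z^3$ we add edges to $S_0$ one at a time, each leading to a new vertex, until all vertices are reached.

{\bf Step 2}. Let $S$ be an extremal net, say of minima with value $c$. We cut each edge of $S$ that does not belong to $S_1$. By the Morse--Bott lemma, near an interior point of such an edge there are coordinates $(s,y)\in\R\times\R^2$, with $|s|<2$ and $|y|<2r$, in which $q=c+|y|^2$. We choose these charts periodically, disjoint, inside $O$, and meeting $\Gamma$ only along $y=0$. In each chart we replace $q$ by
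$$
c+|y|^2+\eta\, b(s)\zeta(y)\,.
$$
Here $b$ is smooth, vanishes for $|s|\geq1$, equals $1-s^2$ near $0$, and satisfies $sb'(s)<0$ for $0<|s|<1$. The smooth function $\zeta\geq0$ has compact support in $|y|<2r$ and equals $1$ for $|y|\leq r$.

For small $\eta>0$, the critical points in the chart are the points with $y=0$ and $|s|\geq1$, and one saddle at the origin with value $c+\eta$. The remaining minima form an extremal net. It consists of $S_1$ and two stubs for each cut edge, so it is collapsible.

Next we place the new saddles on an ordinary net. Let $W$ be the component of $\{q<c+\eta\}$ that contains $S$, for the original $q$. For small $\eta$, its closure lies in an arbitrarily small neighborhood of $S$, inside $O$ and away from the other nets. A graph does not disconnect a connected open subset of $\R^3$, so $W\setminus S$ is connected. The gradient flow of $q$ maps $W\setminus S$ continuously onto the smooth surface $\partial W$. Hence $\partial W$ is connected.

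In each chart $\partial W$ is the cylinder $|y|^2=\eta$. Pinch it to the set $|y|^2=\eta(1-b(s))$. We obtain a connected periodic set $\Sigma$ on which the new function equals $c+\eta$. It is a smooth surface except for conical points at the saddles. Join a base point, by paths in $\Sigma$, to its translates by the lattice generators and to one saddle from each orbit. Put these paths in general position modulo the lattice, letting them follow distinct generators of the cones near the saddles. Their translates form an ordinary net that contains all the new saddles.

{\bf Step 3}. Having treated all extremal nets, we replace each ordinary net, old or new, by the subnet from Step 1. No critical point is lost. We now have an admissible pair $(\tilde q,\tilde\Gamma)$ all of whose nets are collapsible and lie in $O$.

{\bf Step 4}. We work on the quotient torus. Let $\Gamma^1\subset O$ be a graph obtained from $\Gamma^0$ by attaching at a vertex $v$ an edge $E$ with a free end. Let $\mathcal V$ be an open neighborhood of $\Gamma^0$. Take a smooth vector field supported in $O\setminus\Gamma^0$ that is tangent to $E$ and points toward $v$. We let it vanish on $E$ only along a short initial arc contained in $\mathcal V$. In finite time its flow carries $\Gamma^1$ into $\mathcal V$.

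If a diffeomorphism $\phi$ moves $\Gamma^0$ off the image of $B$, we apply this with $\mathcal V$ equal to the $\phi$-preimage of the complement of that image. The composition of $\phi$ with the flow then does the same for $\Gamma^1$. By induction we get a diffeomorphism $\phi$ of $\R^3$, supported in $O$ and commuting with the lattice, such that $\phi(\tilde\Gamma)\cap B=\emptyset$. Put $q'=\tilde q\circ\phi^{-1}$ and $\Gamma'=\phi(\tilde\Gamma)$.

\hfill$\Box$

{\em Proof of Proposition~\ref{an}\/}. Start from $(q_0,\Gamma_0)$ and $O_0=\R^3$. Given the data with index $n-1$, apply Lemma~\ref{move} with $O=O_{n-1}$ and $B=\{|x|\leq n\}$ to obtain $(q_n,\Gamma_n)$. Let $c_1,\dots,c_k$ be the distinct values of $q_n$ on $\Gamma_n$. Let $\chi$ be a smooth periodic function that vanishes near $\Gamma_n$ and equals $1$ on $B$. Choose $\beta>0$ so small that the $c_i$ are more than $6\beta$ apart and $2\beta|\nabla\chi|\leq\frac13|\nabla q_n|$ everywhere. Let $\varphi$ be smooth, with $\varphi'\geq0$ vanishing exactly on the intervals $[c_i-\beta,c_i+\beta]$. Put
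$$
a_n=\varphi(q_n+2\beta\chi)+\varphi(q_n-2\beta\chi)\,,\quad
A=\varphi'(q_n+2\beta\chi)+\varphi'(q_n-2\beta\chi)\,.
$$
Then
\begin{equation}\label{cone}
|\nabla a_n-A\nabla q_n|\leq\tfrac13A|\nabla q_n|\,.
\end{equation}
On $B$ the two arguments of $\varphi$ differ by $4\beta$, so $A>0$ there. This proves $(a)$.

The function $a_n$ is locally constant near $\Gamma_n$. So the support $Z_n$ of $\nabla a_n$ is at a positive distance from $\Gamma_n$. Choose $r_n$ less than half this distance and such that
\begin{equation}\label{cone2}
|\nabla q_n(z)-\nabla q_n(x)|\leq\tfrac13|\nabla q_n(x)|\,,\quad x\in Z_n\,,\ |z-x|\leq r_n\,.
\end{equation}
Let $O_n$ be the intersection of $O_{n-1}$ with the open $r_n$-neighborhood of $\Gamma_n$. This completes the induction.

Given $z$, let $j$ be the first index with $\operatorname{dist}(z,Z_j)\leq r_j$. It exists by $(a)$. Then $z\notin O_j$, so $\nabla q_n(z)$ has the same value $e$ for all $n\geq j$. For these $n$, statement $(b)$ follows from (\ref{cone}) and (\ref{cone2}). For $n<j$ it is vacuous.

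\hfill$\Box$

\section{An Application}\label{s8}

Let $p>1$, with $p<(N+2)/(N-2)$ if $N\geq3$. The profile of a soliton in a weakly inhomogeneous self-focusing medium satisfies
\begin{equation}\label{nls}
-\Delta u+u=|u|^{p-1}u+h(x,u)\,,\quad u\in H^1(\R^N)\,.
\end{equation}
We assume that $h$ is measurable in $x$ and of class $C^2$ in $u$, that $h(x,0)=0$, and that
$$
|h|_*=\sup(|h_u|+|h_{uu}|)<\infty\,.
$$
The solutions are the critical points of the $C^2$ functional
$$
J_h(u)=\frac12\|u\|^2-\int_{\R^N}\Big(\frac{|u|^{p+1}}{p+1}+\int_0^uh(x,s)\,ds\Big)dx\,,
$$
where $\|\cdot\|$ is the norm of $H^1$.

For $h=0$ the positive solutions are the translates $U_z=U(\cdot-z)$ of one radially decreasing function. The operator $J_0''(U_z)$ is invertible on the orthogonal complement of $Y_z=\operatorname{span}\{\partial_jU_z\}$; see \cite{Kw} and \cite[Chapter 4]{AM}. We put $m=J_0(U)$ and
$$
d(h,h')=\sup_{\|u\|\leq\|U\|+1}\|h(\cdot,u)-h'(\cdot,u)\|_{H^{-1}}\,.
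$$
We call $h$ almost periodic if its translates in $x$ are totally bounded with respect to $d$.

\begin{theorem}\label{sol2}
Let $N=2$. There are $\varepsilon_0,C>0$, depending only on $p$, such that for every almost periodic $h$ with $|h|_*\leq\varepsilon_0$ equation (\ref{nls}) has infinitely many positive solutions with $|J_h(u)-m|\leq C|h|_*$.
\end{theorem}

The theorem covers $h=W(x)u$ with $W$ small, bounded and Stepanov almost periodic, that is, with translates precompact in the uniformly local $L^1$ norm. Indeed, they are then precompact in the uniformly local $L^2$ norm, which controls $d$. By scaling, for every bounded Stepanov almost periodic potential $V$ on the plane, the equation
$$
-\Delta u+(V(x)+\lambda)u=|u|^{p-1}u
$$
has infinitely many positive solutions in $H^1(\R^2)$ for all $\lambda>\|V\|_\infty/\varepsilon_0$.

\begin{theorem}\label{sol3}
Let $N\geq3$ and $\eta>0$. There is a smooth $h$ with $|h|_*\leq\eta$ such that (\ref{nls}) has no nonzero solution with $J_h(u)\leq2m-\eta$. The function $h$ is odd in $u$, vanishes unless $|u|$ lies in a compact subset of $(0,\infty)$, and is a uniform limit, with all derivatives, of functions periodic in $x$.
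\end{theorem}

For small $\eta$, the right-hand side $f$ of (\ref{nls}) satisfies the condition $0<fu\leq\theta f_uu^2$ for $u\neq0$, with $\theta<1$, used in \cite{Pa}. The infimum of $J_h$ on the Nehari manifold is close to $m$. So the one-dimensional theorem on critical values near this infimum does not extend to $N\geq3$.

Both proofs use the standard Lyapunov--Schmidt reduction \cite{FW,AM}.

\begin{lemma}\label{ls}
There are $\rho,\varepsilon_0,C>0$ with the following properties. For $|h|_*\leq\varepsilon_0$ and $z\in\R^N$ there is a unique $u_h(z)=U_z+v$ with $v\perp Y_z$, $\|v\|\leq\rho$ and $\nabla J_h(U_z+v)\in Y_z$. The map $z\mapsto u_h(z)$ is injective and of class $C^1$. The function $u_h(z)$ solves (\ref{nls}) if and only if $z$ is a critical point of $\Phi_h(z)=J_h(u_h(z))$. Every solution within a fixed small distance of $\{U_z\}$ has this form. Finally,
\begin{equation}\label{lip}
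\|u_h(z)-u_{h'}(z)\|+|\Phi_h(z)-\Phi_{h'}(z)|\leq C\,d(h,h')\,.
\end{equation}
\end{lemma}

{\em Proof\/}. Let $\Pi_z$ be the projector onto $Y_z^\perp$, and $L_z$ the restriction of $J_0''(U_z)$ to this space. For small $\rho$, and then small $\varepsilon_0$, the map $v\mapsto v-L_z^{-1}\Pi_z\nabla J_h(U_z+v)$ is a contraction of the $\rho$-ball, uniformly in $z$ and $h$. This gives existence, uniqueness and (\ref{lip}). Differentiability follows from the implicit function theorem.

Differentiating the relations $\langle v,\partial_jU_z\rangle=0$, we see that the matrix $\langle\partial_{z_i}u_h,\partial_jU_z\rangle$ is within $O(\rho)$ of a fixed invertible matrix. Hence $\nabla\Phi_h(z)=0$ is equivalent to $\nabla J_h(u_h(z))=0$. The remaining claims hold because the manifold $\{U_z\}$ has a tubular neighborhood of fixed radius.

\hfill$\Box$

{\em Proof of Theorem~\ref{sol2}\/}. Translating $h$ translates $\Phi_h$. By (\ref{lip}), the function $\Phi_h$ is almost periodic. Theorem~\ref{extr} gives infinitely many critical points, and (\ref{lip}) with $h'=0$ gives the energy bound. The negative part of any of these solutions has $L^{p+1}$ norm $O(\varepsilon_0)$. Testing (\ref{nls}) with it, we get
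$$
(1-\varepsilon_0)\|u^-\|^2\leq C\varepsilon_0^{p-1}\|u^-\|^2\,.
$$
So $u\geq0$ for small $\varepsilon_0$, and $u>0$ by the maximum principle.

\hfill$\Box$

{\em Proof of Theorem~\ref{sol3}\/}. Put $M=U(0)$. We consider smooth functions $h$, odd in $u$ and supported in $M/2\leq|u|\leq2M$, that lie in a small open ball of $C^2(\R^N\times\R)$. Let $\mathcal S(h)$ be the set of solutions of the form $u_h(z)$.

{\bf Step 1}. If the ball is small enough, the following facts hold.

$(A)$ Every nonzero solution with $J_h(u)\leq2m-\eta$ lies in $\pm\mathcal S(h)$. Indeed, as $h\to0$ such solutions form bounded Palais--Smale sequences for $J_0$ that stay away from zero. By the splitting theorem \cite[Chapter 8]{Wi}, along a subsequence and up to $o(1)$ they are finite sums of translates of nonzero critical points of $J_0$, whose energies add. Sign-changing critical points have energy at least $2m$. So there is exactly one term, and it is $\pm U_z$.

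$(B)$ By (\ref{lip}) and elliptic estimates, solutions $u_h(z)$ are uniformly close to $U_z$ in $C^2$. The maximum of $U$ is nondegenerate. Hence, for a fixed $\tau_0\in(0,M/4)$, each $u=u_h(z)\in\mathcal S(h)$ has a unique maximum point $x_u$, with $|x_u-z|<1$ and $|u(x_u)-M|<\tau_0/2$. Moreover, the sets $\{u>t\}$ are convex for $t\geq M-\tau_0$.

$(C)$ Suppose that $h$ is periodic, $h_k\to h$ in $C^2$, and $u_k\in\mathcal S(h_k)$. Then, after translations by periods, a subsequence of $u_k$ converges uniformly to an element of $\mathcal S(h)$. This again follows from (\ref{lip}) and elliptic estimates.

$(D)$ If $h$ does not depend on $x$, then $\Phi_h$ is constant and $\mathcal S(h)$ consists of the translates of one function. For general $h$, let $M_h(x)$ be the maximum of that function for the frozen nonlinearity $h(x,\cdot)$. It depends continuously on $h(x,\cdot)$.

{\bf Step 2}. We regard the functions $a_n$ of Proposition~\ref{an} as functions on $\R^N$. Fix a smooth function $\psi$ that is positive on $(0,M/4)$ and zero elsewhere, and put $\Psi(s)=\int_0^s\psi$. Starting from $h_0=0$, we construct periodic nonlinearities
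$$
h_n(x,u)=\sum_{j=1}^n\varepsilon_ja_j(x)\,\psi(u-t_j(x))\,,\quad u\geq0\,.
$$
Here $\varepsilon_j>0$, and the $t_j$ are smooth periodic functions with
\begin{equation}\label{thr}
M-\tau_0<t_j<M_{h_n}\,,\quad j\leq n\,.
\end{equation}
Each term acts only near the top of the soliton. Precisely, there will be radii $\rho_j\leq r_j$ such that for all $u\in\mathcal S(h_n)$ and $j\leq n$
\begin{equation}\label{core}
\begin{gathered}
u(x_u)>t_j(x_u)\,,\qquad u(x)<t_j(x)\ \text{ for } |x-x_u|\geq\rho_j\,,\\
t_j\text{ is constant in a neighborhood of }\{|x-x_u|\leq\rho_j\}\,.
\end{gathered}
\end{equation}

We first draw consequences from (\ref{thr}) and (\ref{core}). By $(B)$, the set $K_j=\{x:u(x)>t_j(x)\}$ coincides with the convex set $\{u>t_j(x_u)\}$, and it lies within distance $r_j$ of $x_u$. Let $e$ be the vector that Proposition~\ref{an}$(b)$ assigns to the first three coordinates of $x_u$. Multiplying (\ref{nls}) by $e\cdot\nabla u$ and integrating by parts, we obtain
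$$
\sum_{j=1}^n\varepsilon_j\int_{K_j}\Psi\big(u-t_j(x_u)\big)\,e\cdot\nabla a_j\,dx=0\,.
$$
All the integrands are nonnegative, and they are positive where $\nabla a_j\neq0$. Hence
\begin{equation}\label{flat}
a_j\text{ is constant on }K_j\,,\quad j\leq n\,.
\end{equation}
Therefore $h_n(x,u(x))=h_n(x_u,u(x))$ for all $x$, and $u(x_u)=M_{h_n}(x_u)$ by $(D)$. On $K=\bigcap_jK_j$ the function $M_{h_n}$ is constant. Outside $K$ we have $u(x)\leq t_j(x)<M_{h_n}(x)$ for some $j$. Thus
\begin{equation}\label{touch}
u(x_u)=M_{h_n}(x_u)\,,\qquad u(x)<M_{h_n}(x)\ \text{ for }x\neq x_u\,.
\end{equation}
This is also true for $n=0$, with $K=\R^N$.

{\bf Step 3}. We pass from $n$ to $n+1$. By $(C)$, there is $\rho_{n+1}\leq r_{n+1}$ such that $K$ contains the ball of radius $2\rho_{n+1}$ about $x_u$, for every $u\in\mathcal S(h_n)$. By $(C)$ and (\ref{touch}), there is $\tau\in(0,\tau_0/4)$ such that all these solutions satisfy $u<M_{h_n}-2\tau$ for $|x-x_u|\geq\rho_{n+1}$.

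Let $t_{n+1}$ be a mollification of $M_{h_n}-\tau$, on a scale less than $\rho_{n+1}$ and so small that $M_{h_n}-2\tau<t_{n+1}<M_{h_n}$. Then (\ref{thr}) and (\ref{core}) hold for $h_n$ and all $j\leq n+1$. These conditions are stable under small uniform perturbations of $M_{h_n}$ and $u$. By $(C)$ and $(D)$, they hold for $h_{n+1}$ whenever $\varepsilon_{n+1}$ is small enough.

{\bf Step 4}. By (\ref{flat}) and Proposition~\ref{an}$(a)$, every $u\in\mathcal S(h_n)$, $n\geq1$, has $|x_u|>n$. So $u_{h_n}(z)$ is not a solution for any $|z|\leq n-1$. By (\ref{lip}) and compactness, the same is true for all $h$ in a closed $C^2$ neighborhood of $h_n$. We let the numbers $\varepsilon_n$ decrease so fast that $h_n$ converges with all derivatives, and the limit $h$ lies in the ball of Step 1 and in each of these neighborhoods. Then $\mathcal S(h)$ is empty, and $(A)$ completes the proof.

\hfill$\Box$

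\end{document}
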